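\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Cyl}{\mathsf{C}}
\newcommand{\Dsc}{\mathsf{D}}
\newcommand{\Reff}{R_{\rm eff}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title{Slow Mixing of Edge Flips on Triangulations of the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the edge flip walk on triangulations of the sphere with $n$ vertices needs at least $n^{3/2-o(1)}$ steps to mix, even from a typical starting point, and that its relaxation time obeys the same bound. This improves Budzinski's lower bound $n^{5/4}$ and disproves his prediction that it is sharp. The test functionals are linear statistics of the area measure in conformal coordinates. An integration by parts gives an exact formula for the energy of a cross-ratio, and this formula controls their Dirichlet form. We also give a sharper bound for triangulations with marked vertices, and state some open questions.
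\end{abstract}

\tableofcontents

\section{Introduction}

The flip walk was introduced in the physics literature \cite{KKM,JKP} to sample two-dimensional quantum gravity. Let $\mc T_n$ be the set of rooted triangulations of the sphere with $n$ vertices, with loops and multiple edges allowed (type I), and let $\m_n$ be the uniform measure on $\mc T_n$. An edge $e$ of a triangulation $T$ is {\em flippable} if its two sides belong to different faces. In that case $T^e$ is obtained by replacing $e$ with the other diagonal of the quadrilateral formed by these faces; otherwise $T^e=T$. One step of the walk $(T(k))_{k\ge0}$ is
\[
T(k+1)=T(k)^{e_k},\qquad e_k\mbox{ uniform among the $3n-6$ edges.}
\]
We write $P$ for the transition kernel, which preserves $\m_n$. The Dirichlet form and the spectral gap are
\[
\mc E(F)=\frac1{2(3n-6)}\,\E\sum_e\big(F(T^e)-F(T)\big)^2,\qquad
\gamma_n=\inf_F\frac{\mc E(F)}{\Var F},
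\]
where $T$ has law $\m_n$.

Budzinski \cite{Bud} proved that the mixing time is at least $cn^{5/4}$. For quadrangulations, Caraceni and Stauffer \cite{CS} showed that the gap lies between $cn^{-11/2}$ and $Cn^{-5/4}$, using the radius as a test function for the upper bound. To our knowledge the exponent $5/4$ has not been improved since. In the closing remarks of \cite{Bud}, Budzinski predicts that it is sharp when the walk starts from a typical triangulation. His reasoning is that distances are of order $n^{1/4}$, and a geodesic is hit about $n^{1/2}$ times in $n^{5/4}$ steps. If its length moved like a random walk, this would be enough to change it macroscopically.

Our starting point is the work of Dub\'edat and Shen \cite{DS} on the stochastic Ricci flow, a reversible evolution of a continuum random surface. Their construction combines three ideas. The test functionals are built from integrals $M(f)$ of smooth functions against the random area measure, in conformal coordinates. Gradients are measured in the $L^2$ space of the random metric itself. The Dirichlet form is then handled by an integration by parts adapted to these two choices. They mention triangle flips as a discrete relative of their flow, and note that it is unclear which discrete dynamics preserve the complex structure. Mixing times are not considered there.

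We use the same three ideas to measure how fast flips move the complex structure. We give the triangulation a random flat metric, with area form $\omega$, and look at the cross-ratio $Z$ of four vertices. The gradient of $Z$ with respect to the metric is a quadratic differential $q$. An integration by parts yields, for every $n\geq4$ and every $\varphi\ge0$,
\begin{equation}\label{e:intro}
\E\Big[\varphi(Z)\,\|q\|^2_{L^2(\omega)}\Big]=\kappa_n\int_\C\varphi(z)\,d^2z,
\qquad \kappa_n\asymp n^{-1/2},
\end{equation}
with an explicit $\kappa_n$. The law of $Z$ is not needed. It follows that the functionals $M(f)$ hardly move until each edge has been flipped about $n^{1/2}$ times. The Gaussian calculus of \cite{DS} is not available here, and its role is taken by Kontsevich's Poisson structure on metric ribbon graphs. We recall the necessary background before stating the main theorem.

\subsection{Strebel surfaces}\label{s:strebel}

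\paragraph{Construction.}
Give each edge $e$ of $T$ a length $\ell_e>0$, viewed as the length of the dual edge $e^*$. For a vertex $x$, let $L_x$ be the sum of the lengths of the edges at $x$, with loops counted twice. Fill the dual face of $x$ with the half-cylinder
\[
\Cyl_x=\{\Im\zeta\ge0\}/L_x\mathbb Z,
\]
completed by a point at infinity which we identify with $x$. The coordinate $e^{2\pi\ii\zeta/L_x}$ identifies $\Cyl_x$ with the unit disc. We obtain a Riemann sphere $\Sigma=\Sigma(T,\ell)$. Away from the vertices it carries the flat metric $|d\zeta|^2$, with area form $\omega$ and with one cone point of angle $3\pi$ for each face of $T$. For a set $A$ of vertices we write $\Sigma[A]=\bigcup_{x\in A}\Cyl_x$. Two cylinders meet exactly when their vertices are adjacent.

A {\em coordinate} is a conformal isomorphism $w:\Sigma\to\hat\C$, and $w_x$ is the image of the vertex $x$. For distinct vertices $a,b,c$, let $z^{abc}$ be the coordinate sending them to $0,\infty,1$. Our discrete area measure is given by
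\begin{equation}\label{e:M}
M^{abc}(f)=\sum_x f(z^{abc}_x).
\end{equation}

\paragraph{Basic properties.}
If $e$ is flippable, the dual graphs of $T$ and $T^e$ become the same ribbon graph when $e^*$ is contracted. Their orthants of lengths therefore share the {\em wall} $\{\ell_e=0\}$. The construction above is a homeomorphism from the space of planar metric ribbon graphs, with valences at least three and $n$ labelled faces, onto $\mc M_{0,n}\times\R_{>0}^n$; see \cite[Section 2]{Kon} and \cite[Chapter XVIII]{ACG}. We use only the following consequence. As long as the other lengths stay positive, cross-ratios of vertices extend continuously to $\ell_e=0$, with values in $\C\setminus\{0,1\}$, and the extensions from $T$ and from $T^e$ agree.

Orient $\partial\Cyl_x$ by increasing $\Re\zeta$. At each corner of $T$, one edge then follows another. Let $\Pi_{ee'}$ be the number of corners where $e'$ follows $e$, minus the number where $e$ follows $e'$, and set
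\[
\{F,G\}=\sum_{e,e'}\Pi_{ee'}\,\partial_eF\,\partial_{e'}G,\qquad \partial_e=\partial/\partial\ell_e .
\]
Up to normalization this is the bracket of \cite{Kon}. If $e$ is flippable, the vector field $V_e=\sum_{e'}\Pi_{ee'}\partial_{e'}$ is the alternating sum of the derivatives in the four sides of the quadrilateral around $e$. It changes sign when $e$ is flipped. If $e$ is not flippable, then $V_e=0$, and $e$ is the only edge at some vertex $x$, so that $\ell_e=L_x$. In both cases $V_eL_y=0$ for every vertex $y$. Hence
\begin{equation}\label{e:casimir}
\{L_y,\cdot\}=0,\qquad \Big\{\sum_e\ell_e,\cdot\Big\}=0 .
\end{equation}

\paragraph{Conventions.}
A {\em labelled} triangulation has vertices numbered $1,\dots,n$ and no root. An orientation-preserving automorphism of a planar map that fixes three vertices is trivial. Thus labelling a sample of $\m_n$ uniformly and forgetting its root gives a uniform labelled triangulation. Labels are carried along by flips, and the labelled walk has a symmetric kernel. The rule for orienting a flipped root edge will play no role.

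Given $T$, the lengths are always independent exponential variables of mean one. We set
\[
\Lambda=\log\frac{\mathrm e\max_xL_x}{\min_e\ell_e},\qquad \Delta=\max_x(\deg x+L_x).
\]
We write $\mc D(u)=\int_\Sigma|\nabla u|^2$ for the conformally invariant Dirichlet integral, and $\mc D_x(u)$ for its part on $\Cyl_x$. For a function $g$ on the vertices, $\mc D_T(g)$ is the sum of $(g(x)-g(y))^2$ over the edges $xy$. The abbreviation w.h.p. means with probability tending to one.

\subsection{Uniform triangulations}\label{s:maps}

\paragraph{Enumeration.}
By \cite{Kri}, the number of rooted triangulations of a $p$-gon with $m$ inner vertices is
\begin{equation}\label{e:enum}
t_{m,p}=\frac{p\,(2p)!}{(p!)^2}\,\frac{4^{m-1}(2p+3m-5)!!}{m!\,(2p+m-1)!!}.
\end{equation}
Put $\lambda=1/(12\sqrt3)$ and $t_j=t_{j-1,1}\asymp\lambda^{-j}j^{-5/2}$ for $j\geq2$. Doubling the root edge and inserting a loop shows that $\#\mc T_n=t_n$. The {\em Boltzmann} triangulation $\mc B_p$ of the $p$-gon gives weight $\lambda^m/W_p$ to each triangulation with $m$ inner vertices. We call $m=|\mc B_p|$ its volume. Stirling's formula gives
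\begin{equation}\label{e:boltz}
W_p\asymp12^pp^{-5/2},\qquad
\P(|\mc B_p|=m)\asymp p^3m^{-5/2}\quad(m\ge p^2),\qquad
\E|\mc B_p|\le Cp^2 .
\end{equation}
Moreover $p^{-2}|\mc B_p|$ converges in law to a positive variable. See \cite{CLG1,CLG2}.

\paragraph{Peeling.}
Reveal the triangle on a boundary edge of $\mc B_p$, $p\geq3$. Either it has a new vertex and leaves one hole of perimeter $p+1$, or it leaves two holes. For $1\le j\le p$, the left and right holes have perimeters $j$ and $p+1-j$ with probability $W_jW_{p+1-j}/W_p$. In all cases the holes contain independent Boltzmann triangulations.

The local limit of $\m_n$ is the uniform infinite planar triangulation (UIPT) of type I. When it is peeled, the finite holes again contain independent Boltzmann triangulations, which are filled in as they appear. We use \cite[Theorems 1 and 2, and Section 6.1]{CLG1}:
\begin{enumerate}
\item The perimeter and volume after $\lfloor jt\rfloor$ steps, divided by $j^{2/3}$ and $j^{4/3}$, converge in law as processes in $t$. The limiting perimeter is a $3/2$-stable process with negative jumps, conditioned to stay positive.
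\item The hull of radius $r$ is the ball about the root with its finite holes filled in, and it is one of the stages of the peeling by layers. Its perimeter and volume, divided by $r^2$ and $r^4$, converge in law to positive variables.
\end{enumerate}
By \eqref{e:enum}, an explored region with perimeter $o(\sqrt n)$ and volume $o(n)$ has asymptotically equivalent probabilities under $\m_n$ and in the UIPT. So the two maps can be coupled to agree w.h.p. for $o(n^{3/4})$ peeling steps, or on a hull of radius $o(n^{1/4})$; see \cite[Section 2]{Bud}.

\paragraph{Degrees.}
The root degree of $\mc B_1$ has an exponential tail \cite[Proposition 30]{CLG2}. Conditioning on the volume and taking a union bound over the root cost only powers of $n$. Adding the lengths, we get under $\m_n$
\begin{equation}\label{e:deg}
\P(\Delta>C\log n)\le n^{-2},\qquad \P(\Lambda>C\log n)\to0 .
\end{equation}

\paragraph{Resistances.}
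Let $B_r(x)$ be the set of vertices within graph distance $r$ of $x$. Consider the loopless (type II) UIPT of \cite{AS}, with root vertex $\rho$. For every $\delta\in(0,1)$, almost surely for all large $R$,
\begin{equation}\label{e:res}
\begin{gathered}
|B_R(\rho)|\ge R^{4-\delta},\qquad
\Reff\big(\rho\leftrightarrow B_R(\rho)^c\big)\le R^\delta,\\
\Reff\big(B_{R^{1-\delta}}(\rho)\leftrightarrow B_R(\rho)^c\big)\ge R^{-\delta}.
\end{gathered}
\end{equation}
These three bounds are due to Angel \cite{Ang}, Gwynne and Miller \cite{GM}, and Lee \cite{Lee}, respectively. The last is the statement $\tilde\zeta=0$ for the UIPT in \cite{Lee}.

\subsection{Main result}

\begin{Thm}\label{t:main}
Let $\eps>0$ and let $T$ have law $\m_n$. For every sequence $k_n\le n^{3/2-\eps}$,
\[
\big\|P^{k_n}(T,\cdot)-\m_n\big\|_{\rm TV}\longrightarrow1\qquad\mbox{in probability.}
\]
Moreover $\gamma_n\le n^{-3/2+\eps}$ for all large $n$. Both statements also hold for the walk in which the root is forgotten.
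\end{Thm}

In particular the prediction of \cite{Bud} is false. We do not prove a matching upper bound on the mixing time.

\begin{Rem}\rm
The energy of a holomorphic map on a compact K\"ahler manifold is a topological quantity. Its use to bound a spectral gap goes back to Hersch \cite{Her} and to Bourguignon, Li and Yau \cite{BLY}. Formula \eqref{e:intro} is an instance of this principle for the forgetful map $\mc M_{0,n}\to\mc M_{0,4}$. Bertola and Korotkin \cite{BK} identified Kontsevich's form with the intersection pairing on a double cover of $\Sigma$, and from that point of view \eqref{e:bilinear} below is Riemann's bilinear relation. They also describe the Dehn twists around strata of codimension two that appear in our proof. A K\"ahler structure for random Delaunay triangulations was found by David and Eynard \cite{DE}. We give direct proofs of what we need.
\end{Rem}

\section{Integration by parts}\label{s:IBP}

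In this section $n\ge4$ is fixed and $T$ is a uniform labelled triangulation. Set
\[
Z=X+\ii Y=z^{123}_4 .
\]
We first show that the squared norm of the gradient of $Z$ is a Poisson bracket. When this bracket is integrated by parts, the walls cancel in pairs. What remains comes from the places where the surface pinches, and these can be counted.

\subsection{Test functionals}

We begin with estimates on a single cylinder. The circle $\partial\Cyl_x$ consists of $\deg x$ arcs $I$, each of which is a side of a dual edge. For a function $u$, let $u_I$ be its mean on $I$ and $\hat u(x)$ its mean on $\partial\Cyl_x$.

\begin{Lem}\label{l:cyl}
Let $u$ be continuous on $\Cyl_x$, with $\mc D_x(u)<\infty$. Then, with a universal constant $C$,
\begin{align}
|u_I-\hat u(x)|^2&\le C\log(\mathrm eL_x/|I|)\,\mc D_x(u),\label{e:cyl1}\\
\sum_I|I|^{1/2}\,|u_I-\hat u(x)|^2&\le C\Delta\,\mc D_x(u).\label{e:cyl2}
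\end{align}
If $u$ is harmonic, and is affine on each arc $I$ with increment $\delta_I$, then
\begin{equation}\label{e:cyl3}
\mc D_x(u)\le C\Lambda\Delta\sum_I|\delta_I|^2 .
\end{equation}
\end{Lem}

\begin{proof}
Let $u_k$ be the Fourier coefficients of the boundary values. Then $2\pi\sum|k||u_k|^2\le\mc D_x(u)$, with equality if $u$ is harmonic. Let $c_k(I)$ be the mean of $e^{-2\pi\ii k\zeta/L_x}$ on $I$. Since $|c_k(I)|\le\min(1,L_x/(|k||I|))$, we have
\[
\sum_{k\ne0}\frac{|c_k(I)|^2}{|k|}\le C\log(\mathrm eL_x/|I|).
\]
Cauchy--Schwarz now gives \eqref{e:cyl1}. It also gives \eqref{e:cyl3}, because in that case $2\pi\ii ku_k=\sum_I\delta_Ic_k(I)$. By Cauchy--Schwarz and Jensen, the left side of \eqref{e:cyl2} is at most
\[
(\deg x)^{1/2}\Big(\int_{\partial\Cyl_x}|u-\hat u(x)|^4\Big)^{1/2}\le C(L_x\deg x)^{1/2}\,\mc D_x(u).
\]
The last step is the Sobolev embedding $H^{1/2}\subset L^4$ on the circle.
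\end{proof}

Applying \eqref{e:cyl1} to the two sides of $e^*$, for an edge $e=xy$ and a function $u$ continuous on $\Sigma$, we get
\begin{equation}\label{e:edge}
|\hat u(x)-\hat u(y)|^2\le C\log\big(\mathrm e\max(L_x,L_y)/\ell_e\big)\,\big(\mc D_x(u)+\mc D_y(u)\big).
\end{equation}

We now compute the gradient of $Z$. In the coordinate $w=z^{123}$, consider the quadratic differential
\[
-\frac1{2\pi}\,\frac{Z(Z-1)}{w(w-1)(w-Z)}\,dw^2=q\,d\zeta^2 .
\]
The flat coordinate $\zeta$ is defined up to sign and translation, so $q$ is a well-defined function away from the cone points and the vertices. Put
\[
\Gamma=\|q\|^2_{L^2(\omega)} .
\]

\begin{Lem}\label{l:grad}
For each $T$, the function $Z$ is real-analytic in $\ell\in(0,\infty)^{3n-6}$, and
\begin{equation}\label{e:bilinear}
\Gamma=\tfrac12\{X,Y\}.
\end{equation}
Moreover, with a universal constant $C$,
\begin{equation}\label{e:tame}
|\partial_eZ|^2\le C\Lambda\Gamma,\qquad \sum_e\ell_e^{1/2}\,|\partial_eZ|^2\le C\Delta\Gamma .
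\end{equation}
\end{Lem}

\begin{proof}
The vertical lines crossing $e^*$ form a strip $S_e\simeq(0,\ell_e)\times\R$. Multiplying $\ell_e$ by $(1+\mu)/(1-\mu)$ stretches this strip horizontally. This is a quasiconformal deformation with Beltrami coefficient $\mu\,d\bar\zeta/d\zeta$ on $S_e$, and zero elsewhere. By the Ahlfors--Bers theorem, $Z$ depends holomorphically on such coefficients. The first variation formula \cite[Chapter V]{Ahl} reads
\[
\dot Z=-\frac1\pi\int_\C\dot\mu(w)\,\frac{Z(Z-1)}{w(w-1)(w-Z)}\,d^2w ,
\]
and this pairing does not depend on the coordinate. Since $d\log\ell_e=2\,d\mu$ at $\mu=0$, we obtain
\begin{equation}\label{e:var}
\ell_e\,\partial_eZ=\int_{S_e}q\,\omega .
\end{equation}

The differential has at most simple poles at the vertices, so $q$ decays exponentially along each cylinder. At distance $t$ from a cone point, $q=O(t^{-2/3})$. Hence $\Gamma<\infty$, and
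\[
Q_x(\zeta)=\int_0^\infty q(\zeta+\ii t)\,dt
\]
is holomorphic in $\Cyl_x$ and continuous up to the boundary. It has boundary mean zero and satisfies $|Q_x'|=|q|$. By Cauchy's theorem, the integral of $q$ along a vertical line in $S_e$ does not depend on the line. If $Q^+$ and $Q^-$ denote the boundary values from the two sides of $e^*$, then \eqref{e:var} says
\begin{equation}\label{e:jump}
Q^++Q^-=\partial_eZ\qquad\mbox{on }e^*.
\end{equation}
Average this over $e^*$ and use \eqref{e:cyl1} and \eqref{e:cyl2}. Since $\sum_x\mc D_x(Q_x)=2\Gamma$, this proves \eqref{e:tame}.

By Stokes' formula, $\Gamma=\frac1{2\ii}\sum_x\oint_{\partial\Cyl_x}\overline{Q_x}\,dQ_x$. Suppose that the $+$ side of $e^*$ is traversed from the cone point $o$ to the cone point $o'$. The other side is traversed backwards, so by \eqref{e:jump} the two sides together contribute
\[
\int_o^{o'}\overline{Q^+}\,dQ^++\int_o^{o'}\overline{(\partial_eZ-Q^+)}\,dQ^+
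=\overline{\partial_eZ}\,\big(Q^+(o')-Q^+(o)\big).
\]
At the cone point of a face with sides $e,e',e''$, there are three boundary values, and \eqref{e:jump} gives their pairwise sums. The value at the corner between $e$ and $e'$ is therefore $\frac12(\partial_e+\partial_{e'}-\partial_{e''})Z$. On the $+$ side, at $o'$, the edge $e'$ follows $e$ and $e$ follows $e''$. At $o$ these orders are reversed. Thus $Q^+(o')-Q^+(o)=\frac12V_eZ$, and
\[
\Gamma=\frac1{4\ii}\{\bar Z,Z\}=\frac12\{X,Y\}.\qedhere
\]
\end{proof}

We also need to know when $Z$ can be large. Let $s=s(T,\ell)$ be the smallest total length of a set of edges whose removal disconnects $\{1,3\}$ from $\{2,4\}$. This is a piecewise linear function of $\ell$, and it takes the same values on the two sides of a wall.

\begin{Lem}\label{l:koebe}
Let $w$ be a coordinate with a vertex at $0$ and a vertex at $\infty$, and let $t\ge0$. Suppose that some vertex has $0<|w|\le1$ and some vertex has $e^t\le|w|<\infty$. Then $u=\min(\log^+|w|,t)$ satisfies $\mc D(u)=2\pi t$ and
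\begin{equation}\label{e:koebe}
|\hat u(x)-u(x)|\le C(1+\sqrt t)\qquad\mbox{for every vertex }x.
\end{equation}
Consequently, for $0<\sigma\leq 1$,
\begin{equation}\label{e:Zbound}
\log(2+|Z|)\le C_n\log\Big(2+\frac{\max_xL_x}\sigma\Big)\qquad\mbox{on }\{s\ge\sigma\}.
\end{equation}
\end{Lem}

\begin{proof}
View $w$ on the interior of $\Cyl_x$ as a univalent function on the unit disc. It omits the positions of all other vertices. We apply Koebe's theorems on the disc of radius $1/2$. If $w_x\notin\{0,\infty\}$, then $\log|w|$ has bounded oscillation there. If $w_x=0$, then $|w|\le C$ there, and if $w_x=\infty$, then $|w|\ge e^t/C$. In every case $u$ has bounded oscillation on this disc. The means of $u$ on the circles of radii $1/2$ and $1$ differ by at most $C\mc D(u)^{1/2}$. This proves \eqref{e:koebe}.

If $s\ge\sigma$, some path from $\{1,3\}$ to $\{2,4\}$ uses only edges of length at least $\sigma/(3n)$. When $|Z|>1$, take $w=z^{123}$ and $t=\log|Z|$, so that $u$ goes from $0$ to $t$ along this path. By \eqref{e:edge} and \eqref{e:koebe},
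\[
t\le C_n\Big(1+\sqrt{t\log(2+\max_xL_x/\sigma)}\Big),
\]
which gives \eqref{e:Zbound}.
\end{proof}

\subsection{Proof of integration by parts}

\begin{Def}
A real function $F(T,\ell)$ is {\em admissible} if the following hold. It is Lipschitz on each closed orthant, and it takes the same values on the two sides of each wall. It vanishes unless $s$ and all the $L_x$ lie in some fixed compact subset of $(0,\infty)$.
\end{Def}

By \eqref{e:Zbound}, $Z$ is bounded on the support of an admissible function. For a real $1$-form $\beta$ on $\C$, we write $\beta_Z(\xi)$ for its value at the point $Z$ on the vector $\xi\in\C$. In this subsection $\nabla F=(\partial_eF)_e$, and constants may depend on $n$.

\begin{Lem}\label{l:IBP}
Let $F$ be admissible, and let $\beta$ be a smooth $1$-form on $\C$ with $d\beta=\varphi\,d^2z$. Then
\begin{equation}\label{e:cacc}
\E\Big[\frac{F^2\,\Gamma}{1+|Z|^2}\Big]\le C_n\,\E\big[|\nabla F|^2\Lambda\log^2(2+|Z|)\big]<\infty,
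\end{equation}
and
\begin{equation}\label{e:IBP}
2\,\E\big[F^2\varphi(Z)\,\Gamma\big]=-\E\big[\beta_Z(\{F^2,Z\})\big].
\end{equation}
\end{Lem}

\begin{proof}
Write $\ell_{(1)}\le\ell_{(2)}\le\cdots$ for the ordered lengths. Suppose first that $F$ also vanishes when $\ell_{(2)}$ is small. Then its support meets the boundary of an orthant only where a single length $\ell_e$ vanishes. This edge $e$ is flippable, because the $L_x$ are bounded below.

We check the regularity of $Z$ near such a point. For fixed $\ell_e>0$, the variable $Z$ is a holomorphic function of the Beltrami parameters $(\mu_{e'})_{e'\ne e}$ in the unit polydisc, and it omits $0,1,\infty$. As $\ell_e\to0$ it converges for real parameters, by Section \ref{s:strebel}. By the theorems of Montel and Vitali, the derivatives $\partial_{e'}Z$ for $e'\ne e$ converge locally uniformly to those of the limit. Then \eqref{e:bilinear} gives $\Gamma\le C(1+|\partial_eZ|)$ locally, and \eqref{e:tame} gives $|\partial_eZ|\le C\Lambda$. This is integrable.

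Let $|\ell|=\sum_e\ell_e$. By the antisymmetry of $\Pi$ and \eqref{e:casimir},
\[
\sum_e\partial_e\Big(e^{-|\ell|}F^2\beta_Z(V_eZ)\Big)
=e^{-|\ell|}\Big(\beta_Z(\{F^2,Z\})+F^2\varphi(Z)\{X,Y\}\Big).
\]
Integrate over each orthant and sum over $T$. The pair $(T,e)$ contributes the boundary term
\[
-\int_{\{\ell_e=0\}}e^{-|\ell|}F^2\beta_Z(V_eZ).
\]
Here $V_e$ is tangent to the wall and changes sign under the flip, while $F$ and $Z$ are unchanged on the wall. So the terms of $(T,e)$ and $(T^e,e)$ cancel, and \eqref{e:IBP} follows.

Apply this to $\beta=\frac12\log(1+|z|^2)\,d\arg z$. This form is smooth on $\C$, and
\[
\varphi=(1+|z|^2)^{-1},\qquad |\beta|\le C\varphi^{1/2}\log(2+|z|).
\]
Using \eqref{e:tame} and Cauchy--Schwarz on the right side of \eqref{e:IBP}, we get \eqref{e:cacc}.

Now let $F$ be any admissible function. Since $\int_0^{1/2}dt/(t\log(1/t))=\infty$, there are Lipschitz functions $\theta_j:[0,\infty)\to[0,1]$, vanishing near $0$ and equal to one on $[1/j,\infty)$, such that $\int\theta_j'(t)^2\,t\log(1/t)\,dt\to0$. For $\Theta_j=\theta_j(\ell_{(2)})$ this implies
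\[
\E\big[F^2\Lambda|\nabla\Theta_j|^2\big]\to0 .
\]
Applying \eqref{e:cacc} to $F\Theta_j$ and using Fatou's lemma proves \eqref{e:cacc} for $F$. In particular $F^2\Gamma$ is integrable. In \eqref{e:IBP} for $F\Theta_j$, the term containing $\nabla\Theta_j$ is at most
\[
C\,\E[F^2\Gamma]^{1/2}\,\E[F^2\Lambda|\nabla\Theta_j|^2]^{1/2},
\]
which tends to zero. The other terms converge by dominated convergence.
\end{proof}

A {\em neck} is a pair of faces that share two edges between two distinct vertices $x,y$, and whose third sides are a loop at $x$ and a loop at $y$. It is an annulus made of two triangles, and its complement consists of two triangulations of the $1$-gon. Let $\kappa_n$ be the expected number of necks separating $\{1,3\}$ from $\{2,4\}$.

There are $n!\,t_n/(6n-12)$ labelled triangulations. The number of labelled triangulations with a distinguished separating neck, and with $j$ vertices on the side of $\{1,3\}$, is $\binom{n-4}{j-2}\,j!\,t_j\,(n-j)!\,t_{n-j}$. Therefore
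\begin{equation}\label{e:kappa}
\begin{split}
\kappa_n&=\frac6{n(n-1)(n-3)\,t_n}\sum_{j=2}^{n-2}j(j-1)\,t_j\,(n-j)(n-j-1)\,t_{n-j}\\
&\asymp n^{-1/2}\sum_{j=2}^{n-2}\frac1{\sqrt{j(n-j)}}\asymp n^{-1/2},
\end{split}
\end{equation}
with universal implied constants.

\begin{Thm}\label{t:energy}
For every measurable $\varphi:\C\to[0,\infty)$,
\[
\E\big[\varphi(Z)\,\Gamma\big]=\kappa_n\int_\C\varphi(z)\,d^2z .
\]
\end{Thm}

\begin{proof}
It suffices to treat smooth, compactly supported $\varphi\ge0$ with integral one. There is then a smooth primitive $\beta$ of $\varphi\,d^2z$ that equals $\frac1{2\pi}d\arg z$ outside a disc. In particular $|\beta|\le C(1+|z|^2)^{-1/2}$.

Let $\Phi$ be a smooth function of $(L_x)$, with values in $[0,1]$ and compact support in $(0,\infty)^n$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $F_\sigma=\Phi\,\chi(s/\sigma)$ is admissible. By \eqref{e:IBP} and \eqref{e:casimir},
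\begin{equation}\label{e:flux}
2\,\E\big[F_\sigma^2\varphi(Z)\Gamma\big]
=-\E\Big[\Phi^2\,\sigma^{-1}(\chi^2)'(s/\sigma)\,\beta_Z(\{s,Z\})\Big].
\end{equation}
We let $\sigma\to0$, allowing constants to depend on $\Phi$ and $\varphi$.

{\em Three short edges.} A bridge of $T$ is not flippable and cuts off only one vertex. So every cut in the definition of $s$ has at least two edges, and $\ell_{(2)}\le s$. Applying \eqref{e:cacc} and \eqref{e:Zbound} to $F_{\sigma/2}$ gives
\[
\E\Big[\frac{\Phi^2\Gamma}{1+|Z|^2};\ s\ge\sigma\Big]
\le C\log^2(1/\sigma)\Big(1+\sigma^{-2}\,\E\big[\Phi^2\Lambda;\ \ell_{(2)}\le\sigma\big]\Big)
\le C\log^3(1/\sigma).
\]
Also
\[
\E\big[\Phi^2\Lambda;\ \ell_{(2)}\le2\sigma,\ \ell_{(3)}\le\sqrt\sigma\big]\le C\sigma^{5/2}\log(1/\sigma).
\]
By \eqref{e:tame} and Cauchy--Schwarz, the event $\{\ell_{(3)}\le\sqrt\sigma\}$ contributes $O(\sigma^{1/4}\log^2(1/\sigma))$ to the right side of \eqref{e:flux}.

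{\em Two short edges.} Suppose that $\sigma$ is small, $\Phi\ne0$, $\sigma\le s\le2\sigma$ and $\ell_{(3)}>\sqrt\sigma$. The minimal cut then consists of two edges $e_1,e_2$. Neither is a bridge, since the $L_x$ are bounded below. Hence $e_1^*\cup e_2^*$ is a simple closed curve through two cone points. The third dual edges at these points lie on opposite sides of the curve, for otherwise one side would be a single cylinder. The two faces therefore form a separating neck. Conversely, every separating neck arises in this way.

Number the edges so that $\Pi_{e_1e_2}=2$. Then $\Pi_{e_1e}+\Pi_{e_2e}=0$ for every other edge $e$, and so
\[
\{s,Z\}=2(\partial_{e_2}-\partial_{e_1})Z .
\]
Fix $s$ and the other lengths, and let $\ell_{e_2}$ run from $0$ to $s$. The two discs bounded by $e_1^*\cup e_2^*$ do not change, and $\ell_{e_2}$ is the offset with which they are glued. Thus $Z$ describes a closed loop, whose monodromy is one Dehn twist about this curve. The direction of the twist is the same for all necks. The group $\pi_1(\C\setminus\{0,1\})$ is the pure mapping class group of the sphere with four marked points, and a twist about a curve separating $\{0,1\}$ from $\{Z,\infty\}$ is conjugate in it to a simple loop around $\infty$; see \cite{FM}. So our loop has winding number $\pm1$ about $0$, with a sign that does not depend on the neck.

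This loop lies near $\infty$. To see this, let $x$ be one of the two vertices of the neck. On $\partial\Cyl_x$, the arc $e_1^*\cup e_2^*$ is flanked by the two sides of the dual of the loop at $x$, and these have length at least $\sqrt\sigma$. Take the flat half-annulus in $\Cyl_x$ centred at the midpoint of the arc, with radii $s$ and $\sqrt\sigma/2$. Its two straight sides are glued to each other in $\Sigma$. The result is an annulus separating $\{1,3\}$ from $\{2,4\}$, of modulus at least $c\log(1/\sigma)$. By Teichm\"uller's modulus theorem \cite[Chapter III]{Ahl}, $|Z|\to\infty$ uniformly as $\sigma\to0$.

For small $\sigma$ we conclude that
\[
\int_0^s\beta_Z(\{s,Z\})\,d\ell_{e_2}=\pm2 .
\]
The factors $\Phi$ and $e^{-|\ell|}$ are constant along the loop, and $\sigma^{-1}(\chi^2)'(s/\sigma)\,ds$ converges to a unit mass at $0$. So \eqref{e:flux} becomes in the limit
\[
\E\big[\Phi^2\varphi(Z)\Gamma\big]=\pm\,\E\sum_{\text{separating necks}}\Phi^2\big|_{\ell_{e_1}=\ell_{e_2}=0}.
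\]
Finally let $\Phi$ increase to one. The right side tends to $\pm\kappa_n$, and the sign is $+$ because the left side is nonnegative.
\end{proof}

\begin{Rem}\rm
Formally, $\kappa_n$ is the volume of a fibre of $\mc M_{0,n}\to\mc M_{0,4}$ divided by the volume of $\mc M_{0,n}$. Both volumes are taken for Kontsevich's class $\frac12\sum L_x^2\psi_x$ and averaged over independent exponential $L_x$ of mean two. For $n=4$ and $n=5$ this ratio is $1/16$ and $24/560=3/70$. These agree with \eqref{e:kappa}, where $(t_2,t_3,t_4,t_5)=(1,4,32,336)$.
\end{Rem}

\section{Slow mixing via Dirichlet forms}

The proof of Theorem \ref{t:main} has three steps. We first deduce from Theorem \ref{t:energy} that the functionals \eqref{e:M} move slowly. This is not yet enough: the walk does not see labels, and an average over labels might be almost deterministic. We therefore show that small hulls are conformally small. From this we deduce that a typical triangulation has a conformally isolated region with a random volume. That volume can be read from the functionals \eqref{e:M} without knowing the labels. From now on, constants do not depend on $n$.

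\subsection{The Dirichlet form of the flip walk}

\begin{Prop}\label{p:slow}
Let $f:\C\to[-1,1]$ be smooth, and let $\bar F(T)=\E[f(Z)\mid T]$. Put
\[
\delta_n(f)=n^{-1/2}\log n\,\Big(1+\int_\C|\nabla f|^2\Big).
\]
Then
\begin{equation}\label{e:slow1}
\E\big[\Var(f(Z)\mid T)\big]+n\,\mc E(\bar F)\le C\delta_n(f).
\end{equation}
Run the stationary labelled walk, give $T(0)$ and $T(k)$ conditionally independent lengths, and call the resulting cross-ratios $Z$ and $Z'$. Then
\begin{equation}\label{e:slow2}
\E|f(Z')-f(Z)|^2\le C(1+k/n)\,\delta_n(f).
\end{equation}
\end{Prop}

\begin{proof}
For a smooth function $g$ on $(0,\infty)$, Cauchy--Schwarz gives
\[
|g(t)-g(0+)|^2\le Ce^{t/2}\int_0^t\sqrt y\,e^{-y/2}g'(y)^2\,dy .
\]
The limit $g(0+)$ exists whenever the right side is finite. Integrating, we get for every $t_0$
\begin{equation}\label{e:hardy}
\int_0^{t_0}|g(t)-g(0+)|^2e^{-t}\,dt\le C\int_0^{t_0}\sqrt t\,g'(t)^2e^{-t}\,dt .
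\end{equation}

Let $F=f(Z)$ and $F_e=\limsup_{\ell_e\to0}F$. Let $\mc G=\{\Delta\le C\log n\}$, with $C$ as in \eqref{e:deg}. When the other lengths are fixed, $\mc G$ has the form $\{\ell_e\le t_0\}$. By \eqref{e:hardy}, \eqref{e:tame} and Theorem \ref{t:energy},
\begin{align*}
\E\sum_e(F-F_e)^2
&\le C\,\E\Big[|\nabla f(Z)|^2\sum_e\ell_e^{1/2}|\partial_eZ|^2;\ \mc G\Big]+Cn\,\P(\mc G^c)\\
&\le C\kappa_n\log n\int_\C|\nabla f|^2+C/n\ \le\ C\delta_n(f).
\end{align*}
By the Efron--Stein inequality, the left side bounds $\E[\Var(F\mid T)]$. If $e$ is flippable, $F_e$ is the same function for $T$ and for $T^e$. Hence $(\bar F(T^e)-\bar F(T))^2$ is at most twice the sum of the conditional means of $(F-F_e)^2$ on these two triangulations. Summing over $T$ and $e$ proves \eqref{e:slow1}.

For $t\in[-1,1]$ we have $1-t^k\le k(1-t)$. The spectral theorem for the labelled walk therefore gives $\E|\bar F(T(k))-\bar F(T(0))|^2\le2k\,\mc E(\bar F)$, and \eqref{e:slow2} follows.
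\end{proof}

\subsection{Conformal size of hulls}

Let $T$ have law $\m_N$, with root vertex $\rho$, and let $a$ be a uniform vertex. Let $H_r(x)$ be the set of vertices that cannot be joined to $a$ by a path avoiding $B_r(x)$. This set contains $B_r(x)$. Both it and its complement are connected, and all its neighbours lie in $H_{r+1}(x)$. In the UIPT we use the same notation, with $a$ at infinity.

\begin{Lem}\label{l:regular}
Let $r=N^{\theta+o(1)}$, where $0<\theta<1/4$. There are deterministic $K=N^{o(1)}$ and $R=rN^{o(1)}$ such that w.h.p. the following hold for $x=\rho$.
\begin{enumerate}
\item $|B_r(x)|\ge r^4/K$ and $|H_{2R}(x)|\le Kr^4$.
\item $\Reff(x\leftrightarrow H_R(x)^c)\le K$.
\item There is a continuous $u:\Sigma\to[0,1]$ with $\mc D(u)\le K$, equal to $1$ on $\Sigma[H_{2r}(x)]$ and to $0$ on $\Sigma[H_R(x)^c]$.
\end{enumerate}
\end{Lem}

\begin{proof}
We first relate the two types of UIPT, by the analogue of the decomposition in \cite[Section 7]{AS}. In type I, the expected number of loops separating the root from infinity is at most $C\sum_jj\,t_j\lambda^j<\infty$. By invariance under rerooting, almost surely every loop lies in a maximal one. Delete the maximal loops with their finite sides, and collapse the resulting faces of degree two. This leaves an infinite loopless triangulation, the {\em core}.

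In a finite triangulation whose root is not a loop, one can do the same, deleting the sides that do not contain the root. The map is recovered by a substitution in each edge of the core, and the number of possible substitutions depends only on the sizes. So the core is uniform given its size. Passing to the local limit, we see that conditionally on the root edge lying outside all loops, the core of the UIPT is the type II UIPT. By rerooting again, \eqref{e:res} holds almost surely in the core, around each of its vertices.

The deleted parts are finite and attached at single vertices, so they do not change distances in the core. The root is at finite distance from the core. Fix a small $\delta>0$ and put $R=\lceil r^{1+2\delta}\rceil$. The volume bounds in (1) hold w.h.p. with $K=N^{C\delta}$, by \eqref{e:res} and the hull estimates of Section \ref{s:maps}. In particular $H_R(\rho)\subset B_{R^5}(\rho)$, so (2) follows from \eqref{e:res} and the monotonicity of resistance.

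The last bound in \eqref{e:res} gives a potential on the core with energy at most $R^\delta$. Extend it by constants to the deleted parts, and set it to one on $H_{3r}(\rho)$; the latter operation does not increase the energy. We obtain a function $g$ with values in $[0,1]$, equal to $1$ on $H_{3r}(\rho)$ and to $0$ outside $H_{R-1}(\rho)$. Its energy is at most $R^\delta$ times the largest edge multiplicity in $H_R(\rho)$.

All these properties are determined by a hull of radius $2R+2=o(N^{1/4})$. They therefore hold w.h.p. in $T$, where this hull w.h.p. does not contain $a$. By \eqref{e:deg}, $\mc D_T(g)\le CR^\delta\log N$.

Define $u$ at the cone point of a face as the average of $g$ over its three corners. Extend $u$ affinely along the dual edges, and harmonically into the cylinders. By \eqref{e:cyl3}, $\mc D(u)\le C\Lambda\Delta\,\mc D_T(g)$. Also $u=g(y)$ on $\Cyl_y$ whenever $g$ is constant on $B_1(y)$. This gives (3) with $K=N^{C\delta}$. To finish, let $\delta$ tend to zero slowly.
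\end{proof}

We now fix $\eps\in(0,1/2)$ and the following scales, with integer parts understood:
\begin{equation}\label{e:scales}
h=n^{\eps/100},\quad v=\frac n{h^{10}},\quad \nu=\frac n{h^{11}},\quad \eta=\frac n{h^{25}},\quad r=\Big(\frac n{h^{27}}\Big)^{1/4},\quad p=\Big(\frac n{h^{28}}\Big)^{1/2}.
\end{equation}
We will look for a region with volume of order $v$ and perimeter at most $p$, and measure its volume to precision $\eta$. The counting of discs in the next proof is in the spirit of \cite{BS}.

\begin{Lem}\label{l:round}
Uniformly in $N\in[v,3v]$, w.h.p. there is a coordinate $w$, with $w_\rho=0$ and $w_a=\infty$, such that
\[
\Sigma[H_r(\rho)]\subset\{|w|<1\},\qquad \#\{y:|w_y|<100\}\le\eta,\qquad \#\{y:|w_y|\le e^h\}\ge2\nu .
\]
\end{Lem}

\begin{proof}
Let $r_*=(v/\sqrt h)^{1/4}$. Let $R$ and $R_*$ be the radii that Lemma \ref{l:regular} associates with $r$ and $r_*$. Call a vertex $x$ {\em regular} if the conclusions of that lemma hold at $x$ for both radii. The root is regular w.h.p. We work on the event $\Lambda,\Delta\le C\log n$, and write $K$ for a deterministic quantity $n^{o(1)}$ that may change from line to line.

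Fix a coordinate with $w_a=\infty$. Let $\tau_x$ be the distance from $w_x$ to the nearest other vertex. For $z\in\C$, let $d(z)$ be the smallest radius of a closed disc centred at $z$ that contains at least $\eta$ vertices. The function $d$ is $1$-Lipschitz.

{\em Few scales occur.} Let $x$ be regular. Let $t_0$ be the distance from $w_x$ to $\Sigma[H_{R_*}(x)^c]$, and $t_1$ the largest distance from $w_x$ to a point of $\Sigma[H_{2r_*}(x)]$.

Suppose that $t=\log(t_0/\tau_x)$ is positive. Apply Lemma \ref{l:koebe} in the coordinate $(w-w_x)/\tau_x$. Then $\hat u=t$ on $H_{R_*}(x)^c$ and $\hat u(x)\le C(1+\sqrt t)$. Also $\mc D_T(\hat u)\le Kt$ by \eqref{e:edge}. The resistance bound (2) gives $(t-\hat u(x))^2\le Kt$, so $t\le K$.

Next, every circle about $w_x$ with radius in $(t_0,t_1)$ meets both connected sets $\Sigma[H_{2r_*}(x)]$ and $\Sigma[H_{R_*}(x)^c]$. The function in (3) takes both values $0$ and $1$ on each such circle, so its Dirichlet integral is at least $c\log(t_1/t_0)$. Combining the two bounds,
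\begin{equation}\label{e:depth}
|w_y-w_x|\le e^K\tau_x\qquad\mbox{for all }y\in B_{2r_*}(x).
\end{equation}

Since $|B_{r_*}(x)|\ge v/(K\sqrt h)\ge2\nu\ge\eta$, we get $\tau_x\le d(w_x)\le e^K\tau_x$. If two regular vertices $x,y$ are within graph distance $2r_*$, then \eqref{e:depth} gives $|\log(\tau_x/\tau_y)|\le K$. A maximal family of regular vertices at mutual distances greater than $2r_*$ has at most $K\sqrt h$ elements, because their balls of radius $r_*$ are disjoint. Therefore
\[
j(x)=\lfloor\log d(w_x)\rfloor
\]
takes at most $K\sqrt h$ values as $x$ ranges over the regular vertices.

{\em Few hulls are long.} Call a regular vertex $x$ {\em long} if $\Sigma[H_r(x)]$ reaches distance $\delta_x=d(w_x)/100$ from $w_x$. For such $x$, let $u$ be the function in (3) for the radius $r$, and put
\[
O_x=\{u>0\}\cap\{|w-w_x|<\delta_x\}\subset\Sigma[H_R(x)].
\]
For $t<\delta_x$, the circle of radius $t$ about $w_x$ contains a point where $u=1$. Let $l(t)$ be the length of its intersection with $O_x$. For almost every $t$, either $l(t)=2\pi t$, or the integral of $|\nabla u|^2$ on the circle is at least $1/l(t)$. Hence $\int_{\delta_x/2}^{\delta_x}dt/l(t)\le K$. By Cauchy--Schwarz, $O_x$ has Euclidean area at least $e^{2j(x)}/K$.

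If $j(x)=j$, then $O_x$ lies in $\{d\le2e^{j+1}\}$. Every point of this set is within distance $2e^{j+1}$ of at least $\eta$ vertices, so the set has area at most $Ce^{2j}N/\eta$.

To bound the overlaps, suppose that $y\notin H_{2R}(x)$ and $x\notin H_{2R}(y)$. The connected set $B_R(y)$ avoids $B_R(x)$ and contains $y$, so it avoids $H_R(x)$. The connected set $H_R(x)$ then avoids $B_R(y)$ and contains $x$, so it avoids $H_R(y)$. Thus, among regular vertices whose sets $H_R$ have a vertex in common, every pair satisfies $y\in H_{2R}(x)$ or $x\in H_{2R}(y)$. Counting pairs with (1), there are at most $Kr^4$ such vertices. So almost every point lies in at most $Kr^4$ of the sets $O_x$.

Comparing areas and summing over $j$, we find that the number of long vertices is at most
\[
K\sqrt h\,r^4N/\eta\le KNh^{-3/2}.
\]
The root vertex is chosen proportionally to its degree, which is at most $\Delta$. Hence w.h.p. it is regular and not long. Normalize $w$ so that $w_\rho=0$ and $d(0)=100$. The first two assertions are then immediate. The third follows from \eqref{e:depth}, since $100e^K\le e^h$.
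\end{proof}

\subsection{Existence of an isolated disc}

Let $\Dsc$ be a triangulation of a polygon, with edge lengths. The interior $\Sigma^\circ(\Dsc)$ of the union of the cylinders of its inner vertices is a Riemann surface, possibly disconnected. It does not depend on the triangulation of the sphere in which $\Dsc$ is placed.

\begin{Def}\label{d:good}
We call $\Dsc$ {\em isolated} if, for at least half of its inner vertices $a$, there is a conformal embedding $\psi:\{|\xi|<1\}\to\Sigma^\circ(\Dsc)$ with $\psi(0)=a$ and the following properties.
\begin{enumerate}
\item All but at most $\eta$ inner vertices lie in $\psi(\{|\xi|\le1/100\})$.
\item At least $\nu$ inner vertices lie in $\psi(\{e^{-h}\le|\xi|\le1/100\})$.
\end{enumerate}
\end{Def}

Let $\mathsf b(m,j)$ be the probability that a uniform triangulation of the $j$-gon with volume $m$ is not isolated.

\begin{Lem}\label{l:good}
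As $n\to\infty$,
\[
\max_{3\le j\le p}\ \frac1v\sum_{m=v}^{2v}\mathsf b(m,j)\longrightarrow0 .
\]
\end{Lem}

\begin{proof}
Peel the UIPT by layers until the perimeter first equals $j$, and let $N_j$ be the number of vertices revealed. The perimeter increases by at most one at each step, and the hull of radius $r-1$ has perimeter of order $r^2\gg p$. So w.h.p., for all $3\le j\le p$, the explored region lies in that hull. Its vertices then belong to $H_r(\rho)$, and $N_j\le v/10$.

By the coupling of Section \ref{s:maps}, the same exploration under $\m_N$ has the same law up to an error $o(1)$ in total variation, uniformly in $N\in[v,3v]$ and in $j$. Given the explored region, its complement $\Dsc$ is a uniform triangulation of the $j$-gon with volume $N-N_j$.

By Lemma \ref{l:round} and Markov's inequality, w.h.p. the following holds for at least $3N/4$ vertices $a$: the explored vertices lie in $H_r(\rho)$, and the coordinate $w$ of that lemma exists. For such $a$, the region $\{|w|>1\}$ is contained in $\Sigma^\circ(\Dsc)$, and $\psi(\xi)=w^{-1}(1/\xi)$ satisfies Definition \ref{d:good}. Thus, uniformly in $N$ and $j$,
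\[
\E\big[\mathsf b(N-N_j,j);\ N_j\le v/10\big]=o(1).
\]
Here $N_j$ is the UIPT variable, whose law does not depend on $N$. Summing over $N\in[v,3v]$ gives $\P(N_j\le v/10)\sum_{m=v}^{2v}\mathsf b(m,j)=o(v)$.
\end{proof}

\begin{Prop}\label{p:bubble}
There is a function $U:\mc T_n\to[v,2v]\cap\mathbb Z$ with the following properties under $\m_n$.
\begin{enumerate}
\item W.h.p., $(T,\ell)$ contains an isolated disc of volume $U(T)$.
\item Uniformly over sets $I$ of integers, $\P(U\in I)\le C|I|/v+o(1)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Peel the UIPT until a finite hole with perimeter at least $\sqrt n/h^{1/4}$ appears. By the scaling limit of the perimeter, this happens w.h.p. within $n^{3/4}/h^{1/4}$ steps. By the coupling with $\m_n$, it suffices to find the disc in this hole. Given its perimeter, the hole contains a Boltzmann triangulation, whose volume is w.h.p. at least $n/h^{3/4}$.

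Explore this triangulation as follows. Call a hole {\em small} if its perimeter is at most $p$. At each step, peel an edge of a hole that is not small, chosen by some fixed rule. Then reveal the contents of any small holes just created. A {\em bubble} is a small hole with perimeter at least $3$ and volume in $[v,2v]$. Stop after the first step that produces a bubble, or when nothing is left to explore. Let $U$ be the volume of the first bubble, with ties broken by a fixed rule. If the procedure fails at any stage, put $U=v$.

Let $S$ be the sum of $j^3$ over all small holes created with perimeter $j\ge3$. By \eqref{e:boltz}, such a hole is a bubble with conditional probability at least $cj^3v^{-3/2}$. At most two bubbles are produced, so
\begin{equation}\label{e:S}
\E S\le Cv^{3/2}.
\end{equation}

We compare $S$ with the number of vertices revealed. In one step, the expected number of new holes with a given perimeter $j\le p/2$ is of order $j^{-5/2}$. This follows from the peeling probabilities and \eqref{e:boltz}, and it is uniform in the perimeter of the hole being peeled. These holes, together with the possible new vertex, reveal at most $C\sqrt p$ vertices on average, and they add at least $cp^{3/2}$ to $S$ on average. A small hole with perimeter $j>p/2$ reveals at most $Cj^2\le2Cj^3/p$ vertices on average. Summing conditional expectations over the steps, the expected number of vertices revealed is at most
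\[
C\,\E S/p\le Cv^{3/2}/p\le Cn/h .
\]
If no bubble is found, the whole Boltzmann triangulation is revealed. By Markov's inequality, this has probability at most $Ch^{-1/4}+o(1)$.

A small hole of perimeter $j$ has a given volume $m\in[v,2v]$ with probability at most $Cj^3v^{-5/2}$, and it is then uniform. By \eqref{e:S}, the expected number of bubbles with volume in $I$ is at most $C|I|/v$. In the same way, the expected number of bubbles that are not isolated is at most $C\max_jv^{-1}\sum_m\mathsf b(m,j)$. This tends to zero by Lemma \ref{l:good}.
\end{proof}

\subsection{Persistence of the volume and slow mixing}

Fix a smooth $f:\hat\C\to[0,1]$, equal to $1$ on $\{|z|\le1\}$ and to $0$ on $\{|z|\ge\mathrm e\}$. Put $f_i(z)=f(e^{-i}z)$. All the $f_i$ have the same Dirichlet integral. A {\em frame} is a quadruple $(a,b,c,i)$, where $a,b,c$ are distinct vertices and $i\in\{0,\dots,h\}$. Its {\em reading} is $M^{abc}(f_i)$.

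\begin{Def}
Let $\mc W(T,\ell)$ be the set of integers $m\in[v,2v]$ such that at least $vn\nu/8$ frames have a reading within $2\eta$ of $m$.
\end{Def}

This set depends neither on the labels nor on the root.

\begin{Lem}\label{l:frames}
For large $n$ and every $(T,\ell)$, the following hold.
\begin{enumerate}
\item $|\mc W(T,\ell)|\le Cv/h^3$.
\item If $(T,\ell)$ contains an isolated disc of volume $m\in[v,2v]$, then at least $vn\nu/4$ frames have a reading in $[m-\eta,m]$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $a,b$ and a coordinate $w$ sending them to $0,\infty$. Since $i\ge0$, the reading of $(a,b,c,i)$ is at least $\#\{x:|w_x|\le|w_c|\}$. So a reading of at most $3v$ is possible for at most $3v$ choices of $c$. In total, at most $3vn^2(h+1)$ frames have such a reading. Each reading is within $2\eta$ of at most $4\eta+1$ integers. Therefore $|\mc W|\le C\eta hn/\nu\le Cv/h^3$.

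For (2), choose $a$ and $\psi$ as in Definition \ref{d:good}. Choose any $b$ that is not an inner vertex of the disc, and any vertex $c$ in $\psi(\{e^{-h}\le|\xi|\le1/100\})$. There are at least $(v/2)(n/2)\nu$ such triples. The function $G=z^{abc}\circ\psi$ is univalent from the unit disc to $\C$, with $G(0)=0$. Let $\varrho=|G'(0)|$. By Koebe's theorems, the image of $G$ contains $\{|z|<\varrho/4\}$, and
\[
\varrho|\xi|/2\le|G(\xi)|\le2\varrho|\xi|\qquad\mbox{for }|\xi|\le1/100 .
\]
At the point $c$ we have $G=1$, so $50\le\varrho\le2e^h$. Thus $i=\lceil\log(\varrho/50)\rceil$ lies in $\{0,\dots,h\}$, and it satisfies $\varrho/50\le e^i$ and $e^{i+1}<\varrho/4$. It follows that $f_i=1$ at all but at most $\eta$ inner vertices of the disc, and that $f_i=0$ at every vertex that is not inner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume $\eps<1/2$. Start the walk from $\m_n$, label the vertices uniformly, and let $k\le n^{3/2-\eps}$. Give $T(0)$ and $T(k)$ conditionally independent lengths $\ell$ and $\ell'$. All estimates below are uniform in $k$.

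A reading is a sum of $n$ terms. Three of them are constant, and \eqref{e:slow2} applies to each of the others. So the change in a given reading between times $0$ and $k$ has second moment at most $Cn^{2-\eps}\log n$. It exceeds $\eta$ with probability at most $Ch^{-50}\log n$. The expected number of frames for which this happens is therefore at most $Cn^3h^{-49}\log n$, whereas $vn\nu\asymp n^3h^{-21}$. So w.h.p. there are fewer than $vn\nu/8$ such frames. By Proposition \ref{p:bubble}(1) and Lemma \ref{l:frames}(2),
\begin{equation}\label{e:dep}
\P\big(U(T(0))\in\mc W(T(k),\ell')\big)\to1 .
\end{equation}
If instead $(T'',\ell'')$ is an independent sample, Proposition \ref{p:bubble}(2) and Lemma \ref{l:frames}(1) give
\begin{equation}\label{e:indep}
\P\big(U(T(0))\in\mc W(T'',\ell'')\big)\le Ch^{-3}+o(1)\to0 .
\end{equation}

Let $G_m(T)=\P(m\in\mc W(T,\ell)\mid T)$. This is a function of the unrooted triangulation, with values in $[0,1]$. For every starting point $T$,
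\[
\|P^k(T,\cdot)-\m_n\|_{\rm TV}\ge\big(P^kG_{U(T)}\big)(T)-\m_n\big(G_{U(T)}\big),
\]
and the same inequality holds when the root is forgotten. By \eqref{e:dep} and \eqref{e:indep}, the mean of the right side tends to one. This proves the first assertion.

For the gap, let $A_m$ be the conditional probability that $U=m$ given the unrooted triangulation. For large $n$, \eqref{e:dep} and \eqref{e:indep} give
\[
\sum_{m=v}^{2v}\Cov\big(A_m(T(0)),G_m(T(k))\big)\ge\frac12\qquad\mbox{for all }k\le k_*=\lfloor n^{3/2-\eps}\rfloor .
\]
Averaging over a binomial $k$, we get the same bound for $k_*$ steps of the lazy kernel $(I+P)/2$. The unrooted walk is reversible, being a factor of the labelled walk, and its gap $\gamma_n'$ is at least $\gamma_n$. For the lazy walk, each covariance is at most $(1-\gamma_n'/2)^{k_*}$. Hence
\[
\gamma_n\le\gamma_n'\le\frac{2\log(2n)}{k_*}.
\]
Since $\eps$ is arbitrary, the theorem follows.
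\end{proof}

\section{Extensions}

The factor $n^{o(1)}$ in Theorem \ref{t:main} comes from removing the labels. If four vertices are followed during the walk, only a logarithm is lost, and the resistance estimates \eqref{e:res} are not needed.

\begin{Thm}
The flip walk on triangulations with $n$ vertices, four of which are marked $1,2,3,4$, has spectral gap at most $Cn^{-3/2}\log n$.
\end{Thm}

\begin{proof}
We use Hersch's test functions. Let $f=(f^1,f^2,f^3)$ be a conformal map from $\hat\C$ to the unit sphere of $\R^3$, sending $0,1,\infty$ to three equally spaced points on the equator. Each component has finite Dirichlet integral. Permuting the labels $1,2,3$ acts on $f(Z)$ by the six rotations that preserve these three points. This group fixes no nonzero vector, so $\E f(Z)=0$ and $\sum_j\Var f^j(Z)=1$. Let $\bar F^j=\E[f^j(Z)\mid T]$, which depends only on the triangulation and the four marks. By \eqref{e:slow1},
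\[
\sum_j\Var\bar F^j\to1,\qquad \sum_j\mc E(\bar F^j)\le Cn^{-3/2}\log n .\qedhere
\]
\end{proof}

\section{Questions and open problems}

\paragraph{Sharpness.}
Theorem \ref{t:energy} is an identity, but our comparison with the flip walk goes in one direction only, and slower functionals may exist.

{\bf Question 1.} Is $\gamma_n=n^{-3/2+o(1)}$?

\paragraph{Scaling limit.}
By Proposition \ref{p:slow}, cross-ratios of vertices barely move in $o(n^{3/2}/\log n)$ steps. The energy in Theorem \ref{t:energy} is the conformally invariant Dirichlet integral, which suggests that they diffuse on the scale $n^{3/2}$.

{\bf Question 2.} Do the measures $n^{-1}M^{123}$ converge to a diffusion on this time scale? If so, how is its Dirichlet form related to that of the stochastic Ricci flow?

\paragraph{Other classes of maps.}
The cancellation of walls in Lemma \ref{l:IBP} uses the fact that every flip is allowed. Excluding loops or multiple edges would create boundary terms.

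{\bf Question 3.} Does Theorem \ref{t:main} hold for loopless or simple triangulations, and for the quadrangulation walk of \cite{CS}?

\begin{thebibliography}{CLG19}

\bibitem[Ahl06]{Ahl} L.~V. Ahlfors. {\em Lectures on quasiconformal mappings}. Second edition, American Mathematical Society, 2006.

\bibitem[Ang03]{Ang} O.~Angel. Growth and percolation on the uniform infinite planar triangulation. {\em Geom. Funct. Anal.} 13, 2003.

\bibitem[AS03]{AS} O.~Angel and O.~Schramm. Uniform infinite planar triangulations. {\em Comm. Math. Phys.} 241, 2003.

\bibitem[ACG11]{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths. {\em Geometry of algebraic curves, Volume II}. Springer, 2011.

\bibitem[BS01]{BS} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. {\em Electron. J. Probab.} 6, 2001.

\bibitem[BK18]{BK} M.~Bertola and D.~Korotkin. Hodge and Prym tau functions, Jenkins--Strebel differentials and combinatorial model of $\mc M_{g,n}$. arXiv:1804.02495.

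\bibitem[BLY94]{BLY} J.-P. Bourguignon, P.~Li and S.-T. Yau. Upper bound for the first eigenvalue of algebraic submanifolds. {\em Comment. Math. Helv.} 69, 1994.

\bibitem[Bud17]{Bud} T.~Budzinski. On the mixing time of the flip walk on triangulations of the sphere. {\em C. R. Math. Acad. Sci. Paris} 355, 2017. arXiv:1611.07324.

\bibitem[CS20]{CS} A.~Caraceni and A.~Stauffer. Polynomial mixing time of edge flips on quadrangulations. {\em Probab. Theory Related Fields} 176, 2020. arXiv:1809.05092.

\bibitem[CLG17]{CLG1} N.~Curien and J.-F. Le~Gall. Scaling limits for the peeling process on random maps. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017. arXiv:1412.5509.

\bibitem[CLG19]{CLG2} N.~Curien and J.-F. Le~Gall. First-passage percolation and local modifications of distances in random triangulations. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019. arXiv:1511.04264.

\bibitem[DE14]{DE} F.~David and B.~Eynard. Planar maps, circle patterns and 2D gravity. {\em Ann. Inst. Henri Poincar\'e D} 1, 2014.

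\bibitem[DS19]{DS} J.~Dub\'edat and H.~Shen. Stochastic Ricci flow on compact surfaces. arXiv:1904.10909.

\bibitem[FM12]{FM} B.~Farb and D.~Margalit. {\em A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem[GM21]{GM} E.~Gwynne and J.~Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. {\em Ann. Probab.} 49, 2021.

\bibitem[Her70]{Her} J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. {\em C. R. Acad. Sci. Paris S\'er. A} 270, 1970.

\bibitem[JKP86]{JKP} J.~Jurkiewicz, A.~Krzywicki and B.~Petersson. A numerical study of discrete Euclidean Polyakov surfaces. {\em Phys. Lett. B} 168, 1986.

\bibitem[KKM85]{KKM} V.~Kazakov, I.~Kostov and A.~Migdal. Critical properties of randomly triangulated planar random surfaces. {\em Phys. Lett. B} 157, 1985.

\bibitem[Kon92]{Kon} M.~Kontsevich. Intersection theory on the moduli space of curves and the matrix Airy function. {\em Comm. Math. Phys.} 147, 1992.

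\bibitem[Kri07]{Kri} M.~Krikun. Explicit enumeration of triangulations with multiple boundaries. {\em Electron. J. Combin.} 14, 2007.

\bibitem[Lee23]{Lee} J.~R. Lee. Relations between scaling exponents in unimodular random graphs. {\em Geom. Funct. Anal.} 33, 2023. arXiv:2007.06548.

\end{thebibliography}

\end{document}
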